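\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lind}{ld}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\ZZ}{{\mathbb Z}}

\title[Koszul property via a trace]{Finite linearity defect and the Koszul property\\ via a trace}
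\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The linearity defect of a module over a noetherian local ring records how long the linear part of its minimal free resolution fails to be exact. Herzog and Iyengar asked whether a local ring must be Koszul once its residue field has finite linearity defect. Kien and Nguyen proved this for Cohen--Macaulay rings of almost minimal multiplicity and residue characteristic zero. We give a short proof of their theorem that uses none of these three hypotheses, and so answers the question for all noetherian local rings. When the defect is finite, the linear part of the resolution of the residue field has Euler characteristic $1$, and a trace argument then forces it to be acyclic.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect_intro}

Many properties of a commutative ring can be read off from the tail of the minimal free resolution of its residue field. The model is the Auslander--Buchsbaum--Serre theorem on regular local rings. Another instance is the theorem of Avramov and Peeva \cite{AP} that a standard graded $k$-algebra is Koszul as soon as $k$ has finite regularity. Over a noetherian local ring $(R,\mm,k)$, the role of regularity is taken by the \emph{linearity defect} $\lind_R$ of Herzog and Iyengar \cite{HI}, recalled in Section~\ref{sect_prelim}. The ring $R$ is called \emph{Koszul} if $\lind_R k=0$, which amounts to $\gr_\mm(R)$ being a Koszul algebra. Herzog and Iyengar settled the graded form of the following question and left the local form open.

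\begin{quest}[{\cite[Question 1.14]{HI}}]
\label{quest_HI}
Is a noetherian local ring $(R,\mm,k)$ with $\lind_R k<\infty$ necessarily Koszul?
\end{quest}

A Cohen--Macaulay local ring has \emph{almost minimal multiplicity} if $e(R)=\codim(R)+2$, where $\codim(R)$ is the embedding dimension minus the dimension. Earlier affirmative answers to Question~\ref{quest_HI} include the following classes of rings.
\begin{enumerate}[\quad\rm (1)]
\item Rings with $\mm^3=0$ (\c{S}ega \cite{Se}) or $\mm^4=0$ (Ahangari Maleki \cite{AM}).
\item Complete intersections and Cohen--Macaulay Golod rings (\c{S}ega \cite{Se} when $\gr_\mm(R)$ is Cohen--Macaulay, Myers \cite{My} in general).
\item Cohen--Macaulay rings of almost minimal multiplicity and of type less than $\codim(R)$, which are always Koszul (Conca, De Negri and Rossi \cite{CDR}).
\end{enumerate}
Kien and Nguyen removed the condition on the type in residue characteristic zero.

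\begin{thm}[{\cite[Theorem 1.3]{KN}}]
\label{thm_KN}
A Cohen--Macaulay local ring $(R,\mm,k)$ of almost minimal multiplicity with $\chara k=0$ and $\lind_R k<\infty$ is Koszul.
\end{thm}

Their proof reduces to dimension at most one by the solution of Sally's conjecture \cite{RV,W}, and writes down equations for an artinian reduction using a theorem of Elias and Valla \cite{EV}. It then follows linearity defects through chains of exact sequences, separately in dimensions $0$ and $1$ and in the Gorenstein and non-Gorenstein cases.

We give a proof with no reductions, no equations and no cases. It does not use the special hypotheses of Theorem~\ref{thm_KN}, and hence it proves more.

\begin{thm}
\label{thm_main}
Let $(R,\mm,k)$ be any commutative noetherian local ring. If $\lind_R k<\infty$, then $\lind_R k=0$.
\end{thm}

Let $C$ be the linear part of the minimal free resolution of $k$. It is a DG algebra on which $E=\Ext_R(k,k)$ acts. The argument has three steps.
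\begin{enumerate}
\item \textbf{Step 1}: If $\lind_R k<\infty$, then $C$ has a finite-dimensional $E$-stable subcomplex $M$ with the same homology, and the Euler characteristic of $M$ is $1$.
\item \textbf{Step 2}: $E$-linear chain maps into $C$ extend along injective quasi-isomorphisms, and the identity is the only $E$-linear chain endomorphism of $C$ that fixes $1$.
\item \textbf{Step 3}: The supertrace on $\Hom_k(M,M)$ therefore extends to a map $\Hom_k(M,C)\to C$. Composing with the multiplication map $C\to\Hom_k(M,C)$ gives an endomorphism of $C$ that fixes $1$ and kills $H_{>0}(C)$. Being the identity, it shows that $H_{>0}(C)=0$.
\end{enumerate}
Beyond the Artin--Rees and Nakayama lemmas, the only input is the textbook description of $E$ by derivations of Tate's resolution (Theorem~\ref{thm_classical}).

Several ingredients have precedents. \c{S}ega \cite{Se} brought Tate resolutions and the algebra $E$ to bear on Question~\ref{quest_HI}. For Cohen--Macaulay rings she also extracted a numerical constraint by evaluating Poincar\'e series at $-1$, to which Step 1 is closely related. The product on $C$, and the fact that the irrelevant ideal of $\gr_\mm(R)$ annihilates $H(C)$, appear in \cite[Section 2]{AM}. Our computation of the Euler characteristic imitates Serre's for Koszul complexes \cite[Chapter IV]{Ser}. The extension property in Step 2 is the usual comparison argument for complexes of injectives. Step 3 is an algebraic form of the transfer of Becker and Gottlieb \cite{BG}, in the trace formalism of Dold and Puppe \cite{DP}. We know of no earlier use of a transfer for this problem.

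\medskip
\noindent\textbf{Organization.} Section~\ref{sect_prelim} describes the complex $C$ and the action of $E$. Steps 1, 2 and 3 occupy Sections~\ref{sect_euler}, \ref{sect_maps} and \ref{sect_proof}, respectively. Section~\ref{sect_remarks} records some consequences and a remaining question.

\section{Preliminaries}
\label{sect_prelim}

Throughout, $(R,\mm,k)$ is a commutative noetherian local ring. We write $|x|$ for the homological degree of $x$, and $[f,g]=fg-(-1)^{|f||g|}gf$ for the graded commutator. All signs depend on homological degrees only.

Let $F$ be an acyclic closure (minimal Tate resolution) of $k$ over $R$, and let
\[
E=\Ext_R(k,k)=H(\Hom_R(F,F)),
\]
with product induced by composition. Elements of $E^n$ have homological degree $-n$. In the next statement, (1) is due to Gulliksen and Schoeller, and (2) goes back to Milnor--Moore, Andr\'e and Sj\"odin.

\begin{thm}[{See \cite[Theorems 6.3.5 and 10.2.1]{Avr}}]
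\label{thm_classical}
With this notation, the following hold.
\begin{enumerate}[\quad\rm (1)]
\item $F$ is a DG $R$-algebra with $F_0=R$, and it is a minimal free resolution of $k$.
\item $E$ is the universal enveloping algebra of a graded Lie $k$-subalgebra $\pi\subseteq E^{\ge1}$. Every homogeneous element of $\pi$ is represented by a cycle of $\Hom_R(F,F)$ that is a derivation of $F$.
\end{enumerate}
\end{thm}

As usual, a graded Lie algebra is closed under squares of odd elements as well as under brackets. Thus (2) says that $\pi$ generates $E$, and that an action of $\pi$ on a graded vector space which respects brackets and these squares extends uniquely to an action of $E$.

The \emph{linear part} of $F$ is the complex
\[
C=\bigoplus_{i,j\ge0}C_{i,j},\qquad C_{i,j}=\mm^jF_i/\mm^{j+1}F_i=(\mm^j/\mm^{j+1})\otimes_k(F_i/\mm F_i).
\]
Its differential $\partial\colon C_{i,j}\to C_{i-1,j+1}$ is induced by that of $F$, and $i$ is the homological degree. By definition,
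\[
\lind_R k=\sup\{i: H_i(C)\ne0\}.
\]
The product of $F$ makes $C$ a bigraded DG algebra, whose part of homological degree $0$ is $\gr_\mm(R)$. Since $\partial F_1=\mm$, we have
\begin{equation}
\label{eq_boundaries}
C_{0,0}=k\qquad\text{and}\qquad C_{0,j+1}=\partial C_{1,j}\quad\text{for all } j\ge0.
\end{equation}

A cycle $\alpha\in\Hom_R(F,F)$ of degree $-n$ induces maps $C_{i,j}\to C_{i-n,j}$ satisfying $\partial\alpha=(-1)^n\alpha\partial$. If $\alpha$ is a boundary, then $\alpha(F)\subseteq\mm F$ by minimality, so the induced maps are zero. Hence $C$ is an $E$-complex in the following sense.

\begin{dfn}
An \emph{$E$-complex} is a left $E$-module $X=\bigoplus_{i,j\in\ZZ}X_{i,j}$ with $E^nX_{i,j}\subseteq X_{i-n,j}$, together with a $k$-linear differential $\partial\colon X_{i,j}\to X_{i-1,j+1}$ such that $\partial(ex)=(-1)^ne\,\partial x$ for $e\in E^n$. A \emph{morphism} of $E$-complexes is an $E$-linear map that preserves bidegrees and commutes with $\partial$.
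\end{dfn}

We call $\partial$ and the homogeneous elements of $\pi$ the \emph{basic operators}. Since $\pi$ generates $E$, a bidegree-preserving $k$-linear map of $E$-complexes is a morphism exactly when it commutes with the basic operators. By Theorem~\ref{thm_classical}, every basic operator $\delta$ acts on $C$ as a derivation:
\begin{equation}
\label{eq_leibniz}
\delta(cc')=\delta(c)c'+(-1)^{|\delta||c|}c\,\delta(c').
\end{equation}

Finally, $E^i=\Hom_k(F_i/\mm F_i,k)$ because $F$ is minimal. Under this identification, the class of a cycle $\alpha$ corresponds to the map $F_i/\mm F_i\to F_0/\mm F_0=k$ induced by $\alpha$. So the action $E^i\times C_{i,0}\to C_{0,0}=k$ is a perfect pairing. Tensoring with $\mm^j/\mm^{j+1}$, we obtain bijections
\begin{equation}
\label{eq_duality}
C_{i,j}\xrightarrow{\ \cong\ }\Hom_k(E^i,C_{0,j}),\qquad c\longmapsto(e\mapsto ec),
\end{equation}
for all $i,j\in\ZZ$. Both sides are zero if $i<0$ or $j<0$.

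\section{The Euler characteristic of the linear part}
\label{sect_euler}

The hypothesis of Theorem~\ref{thm_main} is used only through the following result.

\begin{prop}
\label{prop_euler}
If $\lind_R k<\infty$, then $C$ has a finite-dimensional $E$-subcomplex $M$ such that
\[
H(C/M)=0\qquad\text{and}\qquad\sum_{i,j}(-1)^i\dim_kM_{i,j}=1.
\]
\end{prop}

\begin{proof}
Each $H_i(C)$ is a finitely generated module over $\gr_\mm(R)$. An element $g\in\gr_\mm(R)$ of positive degree has the form $\partial t$ by \eqref{eq_boundaries}, so $gz=\partial(tz)$ for every cycle $z$. Hence each $H_i(C)$ is finite-dimensional over $k$. Since $\lind_R k<\infty$, so is the whole of $H(C)$.

The complex $C$ is the direct sum of its finite-dimensional subcomplexes $C(w)=\bigoplus_{i+j=w}C_{i,j}$. Choose $N\ge0$ such that $C(w)$ is exact for all $w>N$, and put
\[
M=\bigoplus_{w\le N}C(w).
\]
The action of $E$ does not increase $i+j$, so $M$ is an $E$-subcomplex. By the choice of $N$, we have $H(C/M)=0$.

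To compute the alternating sum, consider the subcomplexes $\Fc^w\subseteq F$ given by $\Fc^w_i=\mm^{w-i}F_i$, where $\mm^a=R$ for $a\le0$. Then $\Fc^w/\Fc^{w+1}=C(w)$. Therefore the inclusion $\Fc^w\subseteq\Fc^{N+1}$ is a quasi-isomorphism for every $w>N$. Fix $i$, and let $Z$ and $B$ be the cycles and boundaries of $\Fc^{N+1}$ in degree $i$. For $w\gg0$ we get
\[
Z=B+(Z\cap\mm^{w-i}F_i)\subseteq B+\mm Z,
\]
where the inclusion is the Artin--Rees lemma. Nakayama's lemma gives $Z=B$.

Thus $\Fc^{N+1}$ is exact, and $H(F/\Fc^{N+1})\cong H(F)=k$, concentrated in degree $0$. The complex $F/\Fc^{N+1}$ is bounded, and its term of degree $i$ has length $\sum_j\dim_kM_{i,j}$. The alternating sum of these lengths equals that of the homology, which is $1$.
\end{proof}

\section{Morphisms into the linear part}
\label{sect_maps}

This section needs no hypothesis on $R$. Its purpose is to prove the two properties in Step 2.

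\begin{prop}
\label{prop_maps}
The $E$-complex $C$ has the following properties.
\begin{enumerate}[\quad\rm (1)]
\item A morphism $\varphi\colon C\to C$ with $\varphi(1)=1$ is the identity.
\item If $X$ is an $E$-subcomplex of an $E$-complex $Y$ and $H(Y/X)=0$, then every morphism $\tau\colon X\to C$ extends to a morphism $\Phi\colon Y\to C$.
\end{enumerate}
\end{prop}

For an $E$-complex $X$, write $X^j=\bigoplus_iX_{i,j}$. This is an $E$-module graded by $i$. Both parts of the proposition come from one lemma.

\begin{lem}
\label{lem_cofree}
Let $V$ be a graded left $E$-module, so that $E^nV_i\subseteq V_{i-n}$. Every $k$-linear map $f_0\colon V_0\to C_{0,j}$ extends uniquely to a degree-preserving $E$-linear map $f\colon V\to C^j$. Consequently, a degree-preserving $E$-linear map from a graded submodule of $V$ to $C^j$ extends to $V$.
\end{lem}

\begin{proof}
An extension $f$ must satisfy
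\[
ef(v)=f_0(ev)\qquad\text{for all } v\in V_i \text{ and } e\in E^i.
\]
By \eqref{eq_duality}, this formula defines a unique $k$-linear map $f$, and $f$ agrees with $f_0$ on $V_0$. For $v\in V_i$, $e'\in E^n$ and $e\in E^{i-n}$, we have
\[
e\bigl(e'f(v)\bigr)=f_0(ee'v)=ef(e'v).
\]
Hence $e'f(v)=f(e'v)$, again by \eqref{eq_duality}, and $f$ is $E$-linear.

Given a map on a graded submodule, extend its degree $0$ part $k$-linearly to $V_0$, and then $E$-linearly to $V$. By uniqueness on the submodule, the result extends the given map.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_maps}]
(1) The map $\varphi$ is the identity on $C_{0,0}=k$. Suppose that it is the identity on $C_{0,j}$. By the uniqueness in Lemma~\ref{lem_cofree}, it is the identity on $C^j$. Since it commutes with $\partial$, it is then the identity on $\partial C_{1,j}$, which is $C_{0,j+1}$ by \eqref{eq_boundaries}. Induction on $j$ finishes the proof.

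(2) We construct degree-preserving $E$-linear maps $\Phi^j\colon Y^j\to C^j$ that agree with $\tau$ on $X^j$ and satisfy $\Phi^j\partial=\partial\Phi^{j-1}$. For $j<0$ we have $C^j=0$, and we take $\Phi^j=0$. Suppose that the maps with index less than $j$ have been constructed. On the graded submodule $X^j+\partial Y^{j-1}$ of $Y^j$, put
\[
\psi(x+\partial y)=\tau(x)+\partial\Phi^{j-1}(y)\qquad(x\in X^j,\ y\in Y^{j-1}).
\]
To see that $\psi$ is well defined, suppose that $x+\partial y=0$. Since $H(Y/X)=0$, we can write $y=x'+\partial y'$ with $x'\in X^{j-1}$ and $y'\in Y^{j-2}$. Then $x=-\partial x'$, so
\[
\tau(x)+\partial\Phi^{j-1}(y)=-\partial\tau(x')+\partial\tau(x')+\partial^2\Phi^{j-2}(y')=0.
\]
The map $\psi$ preserves degrees. It is $E$-linear because the rule $\partial e=(-1)^{|e|}e\partial$ holds in both $Y$ and $C$. By Lemma~\ref{lem_cofree}, it extends to the required map $\Phi^j$.
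\end{proof}

\section{Proof of Theorem~\ref{thm_main}}
\label{sect_proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Take $M\subseteq C$ as in Proposition~\ref{prop_euler}, and set
\[
X=\Hom_k(M,M)\ \subseteq\ Y=\Hom_k(M,C).
\]
As $M$ is finite-dimensional, $Y$ is the direct sum of the spaces $Y_{i,j}$ of maps of bidegree $(i,j)$. Let a basic operator $\delta$ act on a homogeneous $f\in Y$ by
\[
\delta\cdot f=\delta\circ f-(-1)^{|\delta||f|}f\circ\delta .
\]
Expanding gives the usual identities
\[
\delta\cdot(\delta'\cdot f)-(-1)^{|\delta||\delta'|}\delta'\cdot(\delta\cdot f)=[\delta,\delta']\cdot f,
\qquad
\delta\cdot(\delta\cdot f)=\delta^2\cdot f\quad(|\delta|\text{ odd}).
\]
So on $Y$ the action of $\pi$ respects brackets and squares, and we have $\partial^2=0$ and $[\partial,\pi]=0$. By Theorem~\ref{thm_classical}(2), this makes $Y$ an $E$-complex, and $X$ is an $E$-subcomplex. The quotient $Y/X=\Hom_k(M,C/M)$ is exact, since $C/M$ is an exact complex of vector spaces.

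\medskip
\noindent\textsf{The multiplication map.} Define $\lambda\colon C\to Y$ by $\lambda(c)(m)=cm$. It preserves bidegrees, and the Leibniz rule \eqref{eq_leibniz} says precisely that $\delta\cdot\lambda(c)=\lambda(\delta c)$ for each basic operator $\delta$. Hence $\lambda$ is a morphism. Note that $\lambda(1)=\id_M\in X$.

\medskip
\noindent\textsf{The trace map.} Let $\str\colon X\to k$ be the supertrace. It is zero on $X_{i,j}$ for $(i,j)\ne(0,0)$, and
\[
\str(f)=\sum_{i,j}(-1)^i\tr(f|_{M_{i,j}})\qquad\text{for } f\in X_{0,0}.
\]
The identity $\tr(fg)=\tr(gf)$ gives $\str(fg)=(-1)^{|f||g|}\str(gf)$ for homogeneous $f,g\in X$. In particular, $\str(\delta\cdot f)=\str[\delta,f]=0$ for each basic operator $\delta$. Basic operators also kill $1\in C$, for degree reasons. Therefore
\[
\tau\colon X\to C,\qquad \tau(f)=\str(f)\cdot1,
\]
is a morphism. By Proposition~\ref{prop_maps}(2), it extends to a morphism $\Phi\colon Y\to C$.

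\medskip
\noindent\textsf{The composite.} By Proposition~\ref{prop_euler},
\[
\Phi\lambda(1)=\tau(\id_M)=\Bigl(\sum_{i,j}(-1)^i\dim_kM_{i,j}\Bigr)\cdot1=1.
\]
Hence $\Phi\lambda=\id_C$ by Proposition~\ref{prop_maps}(1).

Now let $z\in C$ be a cycle of homological degree $i>0$. Then $\lambda(z)$ is a cycle of $Y$. Since $Y/X$ is exact, $\lambda(z)=f+\partial g$ for some $g\in Y$ and some $f\in X$ of homological degree $i$. As $i>0$, we have $\tau(f)=0$, and so
\[
z=\Phi\lambda(z)=\tau(f)+\partial\Phi(g)=\partial\Phi(g).
\]
Thus $H_i(C)=0$ for all $i>0$, that is, $\lind_R k=0$.
\end{proof}

Theorem~\ref{thm_KN} is the special case in which $R$ is Cohen--Macaulay of almost minimal multiplicity and $\chara k=0$.

\section{Questions and remarks}
\label{sect_remarks}

\begin{rem}
A trace argument of this kind requires the Euler characteristic of $M$ to be invertible in $k$. Here it is exactly $1$, which is why the characteristic of $k$ plays no role.
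\end{rem}

\begin{rem}
A local ring is \emph{absolutely Koszul} if all its finitely generated modules have finite linearity defect. By Theorem~\ref{thm_main}, every such ring is Koszul. This answers \cite[Question 9.2]{KN}, which asks for the same conclusion when $\mm^2$ is generated by at most three elements. Theorem~\ref{thm_main} also answers \cite[Question 9.1]{KN}, on artinian rings of positive residue characteristic with $\mm^2$ principal.
\end{rem}

\c{S}ega showed that if $\lind_R k<\infty$, then $E$ is a finitely generated module over the subalgebra $R^!$ generated by $E^1$ \cite[Section 5]{Se}. Our proof needs $H(C)$ to be finite-dimensional, so it does not decide the following related question of hers.

\begin{quest}[{\cite[Question 3]{Se}}]
If $E$ is a finitely generated $R^!$-module, must $E=R^!$?
\end{quest}

\end{document}
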